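\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=30mm]{geometry}
\numberwithin{equation}{section}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ph}{\varphi}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}[section]

\title[The Harris bound for long-range ferromagnets]{The Harris bound for long-range ferromagnets:\\ the effect of disorder on the specific heat}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Harris criterion predicts that a power-law divergence of the specific heat cannot survive quenched disorder. For pinning models this is a theorem, the smoothing inequality of Giacomin and Toninelli. For ferromagnets the classical rigorous results only bound the correlation length or exclude latent heat. We prove the prediction for the $\ph^4$ chain with random mass and for the Ising chain with random magnetic moments, with couplings of order $|x|^{-1-\sigma}$, $0<\sigma<1$, and weak disorder. The second difference of the free energy with step $u$ at the critical point is $O(u^2\log^2(1/u))$, so the specific heat exponent is at most $0$ on both sides of the transition. By a theorem of Slade, the exponent of the pure, weakly coupled $\ph^4$ chain is positive for $\sigma$ slightly above $1/2$. Hence arbitrarily weak disorder changes the critical exponent of this ferromagnet. The proof uses Gaussian and Simon--Lieb inequalities for the disorder-averaged measure, and a smoothing inequality for general one-dimensional systems that links the Giacomin--Toninelli and Aizenman--Wehr phenomena.

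\smallskip
\noindent\emph{AMS subject classification (2020 MSC)}: 82B44, 82B27, 82B20, 60K35.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The disordered Dyson chain}

Given a finite set $\Lambda\subset\Z$ and real numbers $a=\{a_x\}_{x\in\Z}$, called \emph{charges}, we write $\av{\cdot}_{\Lambda,a}$ for the expectation under the probability measure
\begin{equation}\label{eq:model}
\frac1{Z_\Lambda(a)}\exp\Big\{\frac12\sum_{x,y\in\Lambda}J(x-y)\ph_x\ph_y\Big\}\prod_{x\in\Lambda}\mu_{a_x}(\dd\ph_x)
\end{equation}
on $\R^\Lambda$, and $\av{\cdot\,;\cdot}_{\Lambda,a}$ for the covariance. Subscripts are omitted when they are clear. The charges are built from a parameter $h$, a disorder strength $\delta\ge0$, and i.i.d.\ random variables $\{\omega_x\}_{x\in\Z}$. We treat two models together.
\begin{itemize}
\item The \emph{$\ph^4$ chain with random mass} has $\mu_a(\dd\ph)=\ee^{a\ph^2-\lambda\ph^4}\dd\ph$ with a fixed $\lambda>0$, and $a_x=h+\delta\omega_x$ with $h\in\R$.
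\item The \emph{Ising chain with random moments} has for $\mu_a$ the counting measure on $\{\pm\sqrt a\}$, and $a_x=h(1+\delta\omega_x)$ with $h>0$. Thus $h$ is the inverse temperature, and the spin at $x$ carries the moment $\sqrt{1+\delta\omega_x}$.
\end{itemize}
The model is \emph{pure} if $\delta=0$. The average over the disorder is denoted by $\E$, and $\|\Phi\|:=\E[\Phi^2]^{1/2}$.

\begin{assumption}\label{ass:J}
$J$ is even, $J(0)=0$, and there are $\sigma\in(0,1)$ and $c_\pm>0$ such that $c_-|x|^{-1-\sigma}\le J(x)\le c_+|x|^{-1-\sigma}$ for $x\neq0$. We put $\hat J:=\sum_xJ(x)$.
\end{assumption}

\begin{assumption}\label{ass:omega}
$\omega_0$ has a density $p\in C^2(\R)$ that vanishes outside an open interval $I$ and equals $\ee^{-V}$ on $I$. Moreover $V''\ge1$ and $\int_I[(p')^2+(p'')^2]/p<\infty$. For the Ising chain, $I\subseteq(-1,1)$.
\end{assumption}

Examples are the standard Gaussian law for the $\ph^4$ chain and, for both chains, the density proportional to $(1-z^2)^4$ on $(-1,1)$. Let $\beta_0\in(0,\infty)$ be the critical inverse temperature of the pure Ising chain \cite{Dy}.

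\begin{assumption}\label{ass:delta}
For the $\ph^4$ chain, $0<\delta\le\sqrt{2\lambda}$. For the Ising chain, $0<\delta\le1/2$ and $\delta^2(\hat Jh_*+\sqrt{h_*})\le1$, where $h_*:=2\beta_0+1$.
\end{assumption}

These assumptions are in force throughout, except where we speak of the pure model.

\subsection{The free energy density and the critical point}

The quenched free energy
\[
f(h):=\lim_{n\uparrow\infty}\frac1n\E\big[\log Z_{[1,n]}(a)\big]
\]
exists by superadditivity, and it is finite and convex. Put $M_A:=\sum_{x\in A}\ph_x$ and $X_n(h):=\E\av{M_{[1,n]}^2}_{[1,n]}$, which is non-decreasing in $h$. The critical point is the threshold for long-range order,
\[
h_c:=\inf\Big\{h:\ \limsup_{n\uparrow\infty}n^{-2}X_n(h)>0\Big\}.
\]
For the Ising chain, comparison with the pure model gives $2\beta_0/3\le h_c\le2\beta_0$. For the $\ph^4$ chain we check in Section~\ref{sec:finitesize} that $h_c$ is finite.

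The \emph{specific heat} is $f''$. It is a positive measure, and we test it through
\[
D_uf(h):=f(h+u)+f(h-u)-2f(h)=\int\big(u-|h'-h|\big)_+f''(\dd h').
\]
If $f''(h)$ diverges like $|h-h_c|^{-\alpha}$ on at least one side of $h_c$, then $D_uf(h_c)$ is at least of order $u^{2-\alpha}$. The number $\alpha$ is the \emph{specific heat exponent}.

\subsection{The specific heat of the pure model}

Slade \cite[Section 1.4]{Sl} proved the following by a rigorous renormalization group analysis. Let $\epsilon>0$ be small and $\sigma=(1+\epsilon)/2$, and consider on $\Z$ the Hamiltonian
\[
\sum_x\Big(\frac g4\ph_x^4+\frac\nu2\ph_x^2+\frac12\ph_x\big((-\Delta)^{\sigma/2}\ph\big)_x\Big).
\]
For suitable $g$ of order $\epsilon$ there is a critical value $\nu_c$ such that, as $t\downarrow0$, the second $\nu$-derivative of the pressure at $\nu_c+t$ lies between two powers $t^{-\epsilon/(3\sigma)+O(\epsilon^2)}$, up to constants.

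This is the pure $\ph^4$ chain with $J(x)=-((-\Delta)^{\sigma/2})_{0,x}$ for $x\ne0$, $\lambda=g/4$, and $h=-(\nu+\hat J)/2$. This $J$ satisfies Assumption~\ref{ass:J}. The boundary conditions in \cite{Sl} are periodic. They modify the interaction by terms of total weight $o(n)$, which does not affect $f$. Since $\epsilon/(3\sigma)=2\epsilon/3+O(\epsilon^2)$, Slade's theorem has the following consequence.

\begin{proposition}[\cite{Sl}]\label{prop:pure}
For every sufficiently small $\epsilon>0$ there are $J$, with $\sigma=(1+\epsilon)/2$, and $\lambda>0$ such that the pure $\ph^4$ chain satisfies $D_uf\ge u^{2-\epsilon/2}$ at its critical point for all sufficiently small $u>0$.
\end{proposition}

\subsection{Main results: smoothing, disorder relevance, and boundary energy}

Our main result is that no such singularity occurs in the disordered chains.

\begin{theorem}\label{th:main}
For both chains and every compact set $H$ of parameters with $\max H\le h_c$, there are $c,u_0>0$ such that for all $h\in H$ and $u\in(0,u_0)$
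\[
f(h+u)+f(h-u)-2f(h)\le c\,u^2\log^2(1/u).
\]
\end{theorem}

Let $f'_\pm$ be the one-sided derivatives of $f$. By convexity, Theorem~\ref{th:main} gives
\[
f'_+(h_c+u)-f'_-(h_c-u)\le u^{-1}D_{2u}f(h_c)=O\big(u\log^2(1/u)\big).
\]
So the mean of the specific heat over $[h_c-u,h_c+u]$ is $O(\log^2(1/u))$. This is the \emph{Harris bound} $\alpha\le0$, on both sides of $h_c$. Neither the existence of exponents nor any scaling relation is assumed. The next statement is immediate.

\begin{corollary}\label{cor:relevance}
Take $J$ and $\lambda$ as in Proposition~\ref{prop:pure}, and standard Gaussian $\omega_x$. The exponent
\[
2-\liminf_{u\downarrow0}\frac{\log D_uf}{\log u},
\]
evaluated at the critical point, is at least $\epsilon/2$ if $\delta=0$, and it is at most $0$ for every $\delta\in(0,\sqrt{2\lambda}\,]$.
\end{corollary}

For the $\ph^4$ chain we also have bounds at fixed $h$. Define
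\[
\mathcal C_h(x):=\lim_{\Lambda\uparrow\Z}\E\av{\ph_0^2;\ph_x^2}_\Lambda\ge0,\qquad
\chi(h):=\sum_{x\in\Z}\lim_{\Lambda\uparrow\Z}\E\av{\ph_0\ph_x}_\Lambda .
\]
Here $\chi$ is the susceptibility, and $\sum_x\mathcal C_h(x)$ is the fluctuation formula for the specific heat. In the pure model of Proposition~\ref{prop:pure} the specific heat grows like a positive power of $\chi$ \cite{Sl}.

\begin{theorem}\label{th:energy}
For the $\ph^4$ chain there is $c>0$ such that for all $h\le h_c$ and $n\in\N$
\[
\sum_{|x|\le n}\mathcal C_h(x)\le c\log^2(2n)\qquad\text{and}\qquad\sum_{x\in\Z}\mathcal C_h(x)\le c\log^2\big(2+\chi(h)\big).
\]
\end{theorem}

We now state the two ingredients of Theorem~\ref{th:main}. The first does not refer to spins. Let $F_n:\R^n\to\R$ be arbitrary measurable functions, to be thought of as finite-volume free energies, and define the \emph{boundary energy}
\[
W_n:=F_{2n}(a_1,\dots,a_{2n})-F_n(a_1,\dots,a_n)-F_n(a_{n+1},\dots,a_{2n}).
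\]

\begin{theorem}\label{th:general}
Let the charges be of either of the two forms above, and let $H$ be a compact interval of parameters. There is $c>0$, depending only on $H$, $\delta$, and $p$, with the following property. For $[h-u,h+u]\subseteq H$ and $k\ge0$, let $w_{-1}$ and $w_k$ be the suprema of $\|F_1\|$ and of $\|W_{2^k}\|$ over the parameters in $[h-u,h+u]$. If $\sum_{k\ge-1}2^{-k}w_k<\infty$, then $f:=\lim_k2^{-k}\E[F_{2^k}]$ exists on this interval, and for every $m\in\N$
\[
|D_uf(h)|\le c\,u^2\sum_{k=-1}^{m-1}w_k+2\sum_{k\ge m}2^{-k}w_k .
\]
For charges $h+\delta\omega_x$, any $\delta>0$ is allowed.
\end{theorem}

The second ingredient is a bound on the two-point function, up to and slightly beyond $h_c$.

\begin{theorem}\label{th:twopoint}
For both chains there is $c>0$ such that for all $h\le h_c+1$ and all finite sets $A\subseteq\Lambda\subset\Z$
\[
\E\av{M_A^2}_\Lambda\le c\,\big(1+|\Lambda|(h-h_c)_+^2\big)\,|A|^{1+\sigma}.
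\]
\end{theorem}

The two fit together as follows. The couplings across a cut have total weight of order $n^{1-\sigma}$. Using this as the boundary energy in Theorem~\ref{th:general} gives only $\alpha\le2-2\sigma$. But Theorem~\ref{th:twopoint} says that critical correlations at distance $r$ are on average $O(r^{\sigma-1})$. Since $r$ bonds of length $r$ cross the cut, the critical boundary energy is at most of order
\[
\sum_{r\le n}r\cdot r^{-1-\sigma}\cdot r^{\sigma-1}\approx\log n .
\]
As we see next, this is the boundary energy of a pinning model.

\subsection{The Harris criterion, rounding, and smoothing}

\subsubsection{Earlier work}
Harris \cite{Ha} argued that weak disorder alters the critical behavior when $\alpha>0$, and the disordered system is expected to have $\alpha\le0$. See \cite{G} for a mathematical account. For ferromagnets the closest rigorous result is the bound $\nu\ge2/d$ on the correlation length exponent by Chayes, Chayes, Fisher, and Spencer \cite{CCFS1,CCFS2} (see also \cite{vD}). It yields $\alpha\le0$ only through the hyperscaling relation $2-\alpha=d\nu$. Aizenman and Wehr \cite{AW} proved that $f$ is differentiable in low dimensions, which does not exclude any $\alpha<1$. The recent work on the planar random-bond Ising model \cite{OA} concerns the marginal case, where the pure model already has $\alpha=0$.

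The Harris bound itself was proved for pinning models by Giacomin and Toninelli \cite{GT}, with extensions in \cite{CdH,GZ} and a version for the random walk pinning model in \cite{BL}. Their rare stretch argument relies on a phase in which the free energy vanishes, and a ferromagnet has no such phase. To our knowledge, Theorem~\ref{th:main} is the first proof of the Harris bound for a ferromagnet on a Euclidean lattice whose pure version is known to have a continuous transition with $\alpha>0$.

\subsubsection{A common source for two smoothing phenomena}
Our starting point was a question of Giacomin and Zamparo \cite[Section 1.6.2]{GZ}. They ask whether the mechanisms of \cite{GT} and \cite{AW} are connected, and they suggest looking at one-dimensional spin systems with long-range, many-body interactions. Theorem~\ref{th:general} gives such a connection. With $2^m\approx u^{-2}$, and bounds on $W_n$ that are locally uniform in $h$, it yields the following.
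\begin{enumerate}
\item If $\|W_n\|=o(\sqrt n)$, then $D_uf=o(u)$, so a convex $f$ is differentiable. This is the conclusion of \cite{AW}, which also covers the borderline $O(\sqrt n)$. For a spin chain in the random field $a$, with any translation invariant many-body interaction, $|W_n|$ is at most the sum of the sup norms of the terms that cross the cut.
\item If $\|W_n\|=O(n^\zeta)$ with $0<\zeta<1/2$, then $D_uf=O(u^{2-2\zeta})$. Lacoin \cite{La} obtained this exponent at the critical point of pinning models with stretched exponential tails.
\item If $\|W_n\|=O(\log n)$, then $D_uf=O(u^2\log^2(1/u))$. In a pinning model, $\ee^{-W_n}$ is the probability of a contact at site $n$. Hence $0\le W_n\le\log(1+\xi\ee^{-a_n}n^\xi)$ for some constant $\xi$ \cite[Section 3.2]{GZ}. For our disorder laws we thus recover the inequality of \cite{GT}, up to the logarithms.
\end{enumerate}

\subsubsection{Sources of the method, and open problems}
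Moving derivatives in $h$ onto the law of the disorder is the idea of \cite{CCFS1}, which we apply at second order. Doubling estimates for finite-volume free energies are standard for pinning models, see for instance \cite{La}. For $h\le h_c$, Theorem~\ref{th:twopoint} is the analogue of Hutchcroft's bound for long-range percolation \cite{Hu}. Our proof is different. It combines a renormalization in the manner of \cite{NS,DGT} with a Simon--Lieb inequality \cite{Si,Li}, in the form used in \cite{DT}. The new input is that this inequality and the Lebowitz inequality \cite{Le} hold \emph{after averaging over the disorder}. We derive this from the random walk representation of Brydges, Fr\"ohlich, and Spencer \cite{BFS}.

We do not treat the nearest-neighbor model in three dimensions, nor strong disorder, nor the irrelevance of disorder when $\alpha<0$. We do not expect the logarithms in Theorem~\ref{th:main} to be optimal.

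\subsection{Organization of the rest of the paper}
Theorem~\ref{th:general} is proved in Section~\ref{sec:general}. Section~\ref{sec:ineq} establishes the averaged correlation inequalities, and Section~\ref{sec:twopoint} uses them to prove Theorem~\ref{th:twopoint}. Theorems~\ref{th:main} and \ref{th:energy} are proved in Section~\ref{sec:main}. The constant $c$ may change from line to line. It never depends on volumes or length scales.

\section{Smoothing under a bound on the boundary energy}\label{sec:general}

\begin{lemma}\label{lem:score}
For every compact interval $H$ of parameters there is $c>0$ with the following property. Let $\Phi$ be a measurable function of $n$ charges such that $\|\Phi\|\le w$ for all parameters in $[h-u,h+u]\subseteq H$. Then $\E[\Phi]$ is an absolutely continuous function of the parameter on this interval, and
\[
\big|\partial_h\E[\Phi]\big|\le c\sqrt{n\operatorname{Var}[\Phi]}\quad\text{a.e.},\qquad\qquad\big|D_u\E[\Phi](h)\big|\le c\,n\,u^2w .
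\]
\end{lemma}

\begin{proof}
The density $p_h$ of one charge is $\delta^{-1}p((a-h)/\delta)$ or $(h\delta)^{-1}p((a/h-1)/\delta)$. It is $C^2$ in $h$, and its $h$-derivatives vanish wherever $p_h$ does. Put $r_j:=\partial_h^jp_h/p_h$ for $j=1,2$. By Assumption~\ref{ass:omega}, the norms $\|r_j(a_1)\|$ are bounded on $H$; in the second case we use that $I$ is bounded. Moreover $\E[r_1(a_1)]=0$.

The joint density $P_h:=\prod_xp_h(a_x)$ satisfies $\partial_h^jP_h=Q_jP_h$, where
\[
Q_1:=\sum_xr_1(a_x),\qquad Q_2:=\sum_{x\ne y}r_1(a_x)r_1(a_y)+\sum_xr_2(a_x).
\]
Independence gives $\|Q_1\|\le c\sqrt n$ and $\|Q_2\|\le cn$. By Fubini's theorem, $\E[\Phi]$ is a primitive of $\E[\Phi Q_1]=\E[(\Phi-\E[\Phi])Q_1]$, and
\[
D_u\E[\Phi](h)=\int_{-u}^u(u-|t|)\,\E[\Phi Q_2]\big|_{h+t}\,\dd t .
\]
The Cauchy--Schwarz inequality justifies the use of Fubini's theorem and gives both bounds.
\end{proof}

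\begin{proof}[Proof of Theorem~\ref{th:general}]
The charges are i.i.d., so $\E[W_n]=\E[F_{2n}]-2\E[F_n]$. Therefore
\[
f=\E[F_1]+\sum_{k\ge0}2^{-k-1}\E[W_{2^k}],
\]
and the series converges uniformly on $[h-u,h+u]$. The function $W_{2^k}$ depends on $2^{k+1}$ charges. By Lemma~\ref{lem:score}, the second difference of the $k$-th term is at most $cu^2w_k$ in absolute value, and that of $\E[F_1]$ is at most $cu^2w_{-1}$. For $k\ge m$ we use instead the trivial bound $4\cdot2^{-k-1}w_k$.
\end{proof}

\section{Correlation inequalities for the averaged measure}\label{sec:ineq}

From now on, for the Ising chain we only consider $h\le h_*$. This range contains all $h\le h_c+1$.

\subsection{Preliminaries and statement}

In this section we allow in \eqref{eq:model} any symmetric couplings $0\le J_{xy}\le J(x-y)$. We also allow a magnetic term $\sum_xb_x\ph_x$ in the exponent, with $b_x\in[0,1]$. There is no field unless we say so.

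Let $\mathcal P$ be the set of polynomials in $\ph$ with non-negative coefficients. The Griffiths inequalities \cite{Gi} state that $\av F\ge0$ and $\av{F;F'}\ge0$ for $F,F'\in\mathcal P$. Consequently $\av F_{\Lambda,a}$ is non-decreasing in the couplings, the fields, the charges, and $\Lambda$. We use this repeatedly. Put
\[
G_\Lambda(x,y):=\E\av{\ph_x\ph_y}_\Lambda .
\]
For $h$ bounded from above we have the a priori bound
\begin{equation}\label{eq:apriori}
G_\Lambda(x,x)\le c,\qquad\text{and hence}\qquad\E\av{M_A^2}_\Lambda\le c|A|^2 .
\end{equation}
This is obvious for the Ising chain. For the $\ph^4$ chain put $\ell(a):=\log\mu_a(\R)$, so that $|\ell(a)|\le c(1+a^2)$. Then $\log Z_\Lambda(a)$ lies between $\sum_x\ell(a_x)$ and $\sum_x\ell(a_x+\hat J/2)$. By convexity,
\[
\sum_xG_\Lambda(x,x)\le\E\big[\log Z_\Lambda(a+1)-\log Z_\Lambda(a)\big]\le c|\Lambda| .
\]
Since $G_{[-L,L]}(0,0)\le G_{[-2L,2L]}(x,x)$ whenever $|x|\le L$, the bound \eqref{eq:apriori} follows.

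\begin{proposition}\label{prop:ineq}
The following inequalities hold for both chains and every finite $\Lambda$.
\begin{enumerate}
\item[(i)] For all $x,y,z,w\in\Lambda$,
\[
\E\av{\ph_x\ph_y\ph_z\ph_w}_\Lambda\le G_\Lambda(x,y)G_\Lambda(z,w)+G_\Lambda(x,z)G_\Lambda(y,w)+G_\Lambda(x,w)G_\Lambda(y,z).
\]
\item[(ii)] For $x\in S\subseteq\Lambda$ and $z\in\Lambda$,
\[
G_\Lambda(x,z)\le G_S(x,z)\mathbf 1_{\{z\in S\}}+\sum_{v\in S}\sum_{y\in\Lambda\setminus S}G_S(x,v)J_{vy}G_\Lambda(y,z).
\]
\item[(iii)] Let $\av\cdot^b_\Lambda$ have the field $b\in(0,1]$ on $A\subseteq\Lambda$ and no field elsewhere, and put $\mathfrak m:=\E\av{M_A}^b_\Lambda$. Then
\[
\mathfrak m\le b\,\E\av{M_A^2}_\Lambda\qquad\text{and}\qquad\E\av{M_A^2}^b_\Lambda\le\mathfrak m^2+\mathfrak m/b .
\]
\end{enumerate}
\end{proposition}

These bounds do not follow by averaging their classical versions at fixed charges. The reason is that quenched correlations are increasing in the charges, so the FKG inequality for product measures gives
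\[
\E\big[\av{\ph_x\ph_y}\av{\ph_z\ph_w}\big]\ge G_\Lambda(x,y)G_\Lambda(z,w),
\]
which is the wrong direction for that purpose. Subtracting this from (i), however, gives
\begin{equation}\label{eq:truncated}
\E\av{\ph_x\ph_y;\ph_z\ph_w}_\Lambda\le G_\Lambda(x,z)G_\Lambda(y,w)+G_\Lambda(x,w)G_\Lambda(y,z).
\end{equation}
Summing (i) over $A^4$ gives
\begin{equation}\label{eq:fourth}
\E\av{M_A^4}_\Lambda\le3\big(\E\av{M_A^2}_\Lambda\big)^2 .
\end{equation}

\subsection{The random walk representation and a domination lemma}\label{sec:walk}

In this subsection the single-site measure is $g_a(\ph^2)\dd\ph$, with $g_a(s):=\ee^{as-\lambda s^2}$, and fields are allowed. For $t\in[0,\infty)^\Lambda$ define
\[
z_t(a):=\exp\Big\{\sum_x(2a_xt_x-4\lambda t_x^2)\Big\}\frac{Z_\Lambda(a-4\lambda t)}{Z_\Lambda(a)} .
\]
We have $g_a(s+2\tau)=\ee^{2a\tau-4\lambda\tau^2}g_{a-4\lambda\tau}(s)$. So if every $g_{a_x}(\ph_x^2)$ in the numerator of $\av F_a$ is replaced by $g_{a_x}(\ph_x^2+2t_x)$, the result is $z_t(a)\av F_{a-4\lambda t}$.

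For $x,v\in S\subseteq\Lambda$ define a measure $\nu^S_{x,v}$ on $[0,\infty)^S$ by
\[
\int\psi\,\dd\nu^S_{x,v}:=\sum_{k\ge0}\ \sum_{\substack{x_0,\dots,x_k\in S\\x_0=x,\ x_k=v}}\ \prod_{i=1}^kJ_{x_{i-1}x_i}\int_{(0,\infty)^{k+1}}\psi\Big(\sum_{i=0}^k\tau_ie_{x_i}\Big)\dd\tau ,
\]
where the $e_y$ are the coordinate vectors. This measure depends only on the couplings inside $S$. The representation of \cite{BFS}, stopped on leaving $S$, states that for $F\in\mathcal P$
\begin{equation}\label{eq:BFS}
\av{\ph_xF}_a=\sum_{v\in S}\int z_t(a)\av{\mathcal D_vF}_{a-4\lambda t}\,\nu^S_{x,v}(\dd t),
\end{equation}
where
\[
\mathcal D_vF:=\frac{\partial F}{\partial\ph_v}+\Big(b_v+\sum_{y\in\Lambda\setminus S}J_{vy}\ph_y\Big)F\in\mathcal P .
\]
We recall the proof. The function $\ph\,g_a(\ph^2)$ is minus the derivative of $\int_0^\infty g_a(\ph^2+2\tau)\dd\tau$. An integration by parts in $\ph_x$ therefore replaces $g_{a_x}(\ph_x^2)$ by this integral, and $\ph_xF$ by $\mathcal D_xF+\sum_{y\in S}J_{xy}\ph_yF$. We repeat the operation on the terms $\ph_yF$. At fixed $a$ we have $z_t(a)\le C\exp\{-2\hat J\sum_yt_y\}$ and $\av{\ph_yF}_{a-4\lambda t}\le\av{\ph_yF}_a$. Hence the remainder after $k$ steps is $O(2^{-k})$, which proves \eqref{eq:BFS}.

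When \eqref{eq:BFS} is averaged, the weight $z_t$ favors large charges along the walk, while the shift by $-4\lambda t$ lowers them. The next lemma says that the second effect prevails.

\begin{lemma}\label{lem:domination}
Let the charges be i.i.d.\ with density $\ee^{-U}$ on an open interval $\mathcal I$, with $U\in C^2(\mathcal I)$ and all exponential moments finite. Suppose that
\begin{equation}\label{eq:condition}
U''(a_x)+\av{\ph_x^2;\ph_x^2}_a\ge\frac1{2\lambda}\qquad\text{for all }x\in\Lambda\text{ and }a\in\mathcal I^\Lambda .
\end{equation}
Then for all $t\in[0,\infty)^\Lambda$ and $F\in\mathcal P$
\[
\E\big[z_t(a)\av F_{a-4\lambda t}\big]\le\E[z_t(a)]\ \E\av F_a .
\]
\end{lemma}

\begin{proof}
Give $a$ the law with density $z_t/\E[z_t]$ with respect to the original one, and put $a':=a-4\lambda t$. We shall show that the conditional law of each $a'_x$, given all the other coordinates, is stochastically dominated by $\ee^{-U}$. The same then holds given any subset of the other coordinates, because that conditional law is a mixture of the previous ones. Sampling the coordinates one at a time, we can thus couple $a'$ below a vector with the original product law. Since $\av F_a$ is increasing in $a$, the lemma follows.

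\smallskip
\noindent\emph{The one-site domination.} Fix $x$ and the charges $a_y\in\mathcal I$ for $y\ne x$, and put $s:=4\lambda t_x$. By monotonicity in the charges at the sites $y\neq x$,
\begin{align*}
\partial_{a_x}\log z_t(a)&=2t_x+\av{\ph_x^2}_{a-4\lambda t}-\av{\ph_x^2}_a\\
&\le2t_x+\av{\ph_x^2}_{a-se_x}-\av{\ph_x^2}_a
=\int_0^s\Big(\frac1{2\lambda}-\av{\ph_x^2;\ph_x^2}_{a-re_x}\Big)\dd r .
\end{align*}
If both $a_x$ and $a_x-s$ belong to $\mathcal I$, then by \eqref{eq:condition} the last integral is at most $U'(a_x)-U'(a_x-s)$.

The conditional density $q$ of $a'_x$ vanishes outside $\mathcal I-s$, and $q(a_x-s)$ is proportional to $\ee^{-U(a_x)}z_t(a)$. The bound just obtained says that $q/\ee^{-U}$ is non-increasing on $\mathcal I\cap(\mathcal I-s)$. The original density vanishes to the left of $\mathcal I$, and $q$ vanishes to the right of $\mathcal I-s$. Hence $q$ is at least the original density to the left of some point, and at most the original density to its right. This implies stochastic domination.
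\end{proof}

\subsection{Proof of the averaged inequalities}

\begin{proof}[Proof of Proposition~\ref{prop:ineq}]
We first prove (i)--(iii) for the soft spins of Section~\ref{sec:walk}, assuming \eqref{eq:condition}. Define $\Gamma_S(x,v):=\int\E[z_t]\,\nu^S_{x,v}(\dd t)$. Averaging \eqref{eq:BFS} and applying Lemma~\ref{lem:domination}, we get
\begin{equation}\label{eq:master}
\E\av{\ph_xF}\le\sum_{v\in S}\Gamma_S(x,v)\,\E\av{\mathcal D_vF}\qquad\text{for }F\in\mathcal P .
\end{equation}
Next, note that
\[
\log\frac{Z_\Lambda(a-4\lambda t)}{Z_\Lambda(a)}=-4\lambda\int_0^1\sum_yt_y\av{\ph_y^2}_{a-4\lambda rt}\,\dd r .
\]
For $t$ supported in $S$, it follows that $z_t$ can only increase if we remove the field and replace $\Lambda$ by $S$. After this replacement, \eqref{eq:BFS} with $F=\ph_v$ identifies $\int\E[z_t]\,\nu^S_{x,v}(\dd t)$ with $G_S(x,v)$. Therefore
\begin{equation}\label{eq:Gamma}
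\Gamma_S(x,v)\le G_S(x,v).
\end{equation}
Part (i) follows from \eqref{eq:master} and \eqref{eq:Gamma} with $S=\Lambda$ and $F=\ph_y\ph_z\ph_w$. Part (ii) follows with $F=\ph_z$.

For part (iii) take $S=\Lambda$ and the field $b$ on $A$. The identity \eqref{eq:BFS} with $F=1$ gives $\mathfrak m=b\sum_{x,v\in A}\Gamma_\Lambda(x,v)$, so \eqref{eq:Gamma} yields the first bound. Summing \eqref{eq:master} with $F=M_A$ over $x\in A$ gives
\[
\E\av{M_A^2}^b_\Lambda\le\sum_{x,v\in A}\Gamma_\Lambda(x,v)\,(1+b\mathfrak m)=\mathfrak m/b+\mathfrak m^2 .
\]

\smallskip
\noindent\emph{The $\ph^4$ chain.} Here $U''\ge\delta^{-2}\ge1/(2\lambda)$, so \eqref{eq:condition} holds.

\smallskip
\noindent\emph{The Ising chain.} Fix $\Lambda$, the couplings, and the field. The Ising charges $a$ belong to the cube $\mathcal K:=[h/2,3h/2]^\Lambda$. We approximate the model by soft spins with charges $2\lambda a_x$, that is, with single-site weights proportional to $\ee^{-\lambda(\ph_x^2-a_x)^2}$, and let $\lambda\uparrow\infty$.

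For $s\in(0,\infty)^\Lambda$ let $\mathcal Z_F(s)$ be $\prod_xs_x^{-1/2}$ times the unnormalized Ising expectation of $F$ with charges $s$. Set $\mathcal Z_F:=0$ elsewhere. Let $k_\lambda$ be the probability density on $\R^\Lambda$ proportional to $\ee^{-\lambda|s|^2}$. The change of variables $s_x=\ph_x^2$ shows that in the soft model
\[
\av F=\frac{(\mathcal Z_F*k_\lambda)(a)}{(\mathcal Z_1*k_\lambda)(a)},\qquad
\av{\ph_x^2;\ph_x^2}=\frac1{2\lambda}+\frac1{4\lambda^2}\,\partial_{a_x}^2\log(\mathcal Z_1*k_\lambda)(a).
\]
The function $\mathcal Z_F$ is smooth near $\mathcal K$, and it is integrable against $\ee^{-C|s|}$ for some $C$. So $\mathcal Z_F*k_\lambda\to\mathcal Z_F$ uniformly on $\mathcal K$, together with all derivatives. In particular (i)--(iii) pass to the limit, and it remains to check \eqref{eq:condition} for large $\lambda$.

The soft charges have $U''\ge(2\lambda h\delta)^{-2}$. It is therefore enough to show that
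\begin{equation}\label{eq:isingcond}
(h\delta)^{-2}+\partial_{s_x}^2\log\mathcal Z_1(s)>0\qquad\text{on }\mathcal K .
\end{equation}
Let $\psi(r)$ be the logarithm of the Ising partition function, as a function of $r=\sqrt{s_x}$. It is convex, and $|\psi'|\le\hat J\sqrt{3h/2}+1$. Hence
\[
\partial_{s_x}^2\log\mathcal Z_1=\frac1{2s_x^2}+\frac{\psi''(r)}{4r^2}-\frac{\psi'(r)}{4r^3}
\ge-\frac{\hat J\sqrt{3h/2}+1}{4(h/2)^{3/2}}>-\frac{\hat Jh+\sqrt h}{h^2}.
\]
Assumption~\ref{ass:delta} and $h\le h_*$ now give \eqref{eq:isingcond}.
\end{proof}

\section{The two-point function near the critical point}\label{sec:twopoint}

\subsection{A finite-size criterion}\label{sec:finitesize}

\begin{lemma}\label{lem:finitesize}
There is $K$, depending only on $J$, such that if $X_L(h)\ge KL^{1+\sigma}$ for some $L\in\N$, then $\limsup_nn^{-2}X_n(h)>0$.
\end{lemma}

\begin{proof}
Put $\theta^2:=X_L(h)/2$. By \eqref{eq:fourth} and the Paley--Zygmund inequality, the event $|M_{[1,L]}|\ge\theta$ has probability at least $1/12$ under $\E\av\cdot_{[1,L]}$.

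\smallskip
\noindent\emph{Reduction to percolation.} Split $[1,NL]$ into consecutive intervals $B_1,\dots,B_N$ of length $L$. For $i\ne j$, lower all couplings between $B_i$ and $B_j$ to $K_{ij}:=c_-(2L|i-j|)^{-1-\sigma}$. This can only decrease $X_{NL}$. The interaction between the intervals becomes $\sum_{i<j}K_{ij}M_{B_i}M_{B_j}$.

Fix the charges, and let $\mathsf Q$ be the product of the Gibbs measures of the intervals. Under $\mathsf Q$ we can write $M_{B_i}=\rho_is_i$, where the $\rho_i\ge0$ and the fair signs $s_i$ are all independent. Consider the Ising model for the signs with couplings $K_{ij}\rho_i\rho_j$. Let $Y(\rho)$ be its partition function, and $\Psi(\rho)$ its expectation of $(\sum_i\rho_is_i)^2$. Both are increasing in $\rho$. By the FKG inequality for product measures,
\[
\av{M_{[1,NL]}^2}\ge\frac{\mathsf Q[Y\Psi]}{\mathsf Q[Y]}\ge\mathsf Q[\Psi].
\]
After averaging over the charges, the $\rho_i$ are i.i.d. Call $i$ \emph{active} if $\rho_i\ge\theta$, which has probability at least $1/12$.

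Ising correlations are connection probabilities in the random-cluster model. That model dominates the percolation in which the edges $ij$ are open independently with probabilities $\tanh(K_{ij}\rho_i\rho_j)$ \cite[Chapters 1 and 3]{Gr}. Since $1-\tanh z\le\ee^{-z}$, we obtain
\begin{equation}\label{eq:perco}
X_{NL}(h)\ge\theta^2\,\mathsf E\big[(\text{size of the largest cluster in }[1,N])^2\big].
\end{equation}
Here $\mathsf E$ refers to the percolation on the active sites in which $i$ and $j$ are joined, independently, with probability $1-\exp\{-\kappa|i-j|^{-1-\sigma}\}$, where $\kappa:=c_-K/8$.

\smallskip
\noindent\emph{Renormalization.} Put $n_0:=60$, and for $k\ge1$ put $m_k:=(k+1)^2$ and $n_k:=m_kn_{k-1}$. A $k$-block is an interval $(jn_k,(j+1)n_k]$. A $0$-block is \emph{good} if it contains an active site, and its \emph{core} is the first such site. A $k$-block is good if at most one of its $(k-1)$-blocks is not good, and the cores of any two good ones are joined by an edge. Its core is the union of these cores. Thus the core of a good $k$-block is connected, and its size is at least
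\[
\prod_{j=1}^k(m_j-1)\ge\frac12\prod_{j=1}^km_j=\frac{n_k}{120}.
\]
Let $\varepsilon_k$ be the probability that a $k$-block is not good. Then $\varepsilon_0\le(11/12)^{60}\le1/96$. By independence,
\[
\varepsilon_k\le\tfrac12m_k^2\varepsilon_{k-1}^2+m_k^2\exp\big\{-120^{-2}\kappa\,n_{k-1}^{1-\sigma}m_k^{-1-\sigma}\big\}.
\]
We have $n_{k-1}=60(k!)^2$ and $\sigma<1$. So we can choose $K$ so large that the last term is at most $1/(12m_{k+1}^2)$ for every $k\ge1$.

We claim that $\varepsilon_k\le1/(6m_{k+1}^2)$ for all $k$. This holds for $k=0$. If it holds for $k-1$, then the first term above is at most $1/(72m_k^2)$. This is less than $1/(12m_{k+1}^2)$ because $m_{k+1}/m_k\le9/4$, which proves the claim. Now \eqref{eq:perco} gives $X_{n_kL}(h)\ge\frac12\theta^2(n_k/120)^2$ for all $k$.
\end{proof}

We can now check that $h_c$ is finite for the $\ph^4$ chain. We have $X_1(h)\to\infty$ as $h\uparrow+\infty$, so Lemma~\ref{lem:finitesize} gives $h_c<+\infty$. Proposition~\ref{prop:ineq}(ii) with $S=\{x\}$ shows that $\chi_\Lambda:=\max_x\sum_zG_\Lambda(x,z)$ satisfies $\chi_\Lambda\le X_1(1+\hat J\chi_\Lambda)$. Since $X_1(h)\to0$ as $h\downarrow-\infty$, we get $X_n(h)=O(n)$ for very negative $h$. Hence $h_c>-\infty$.

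For both chains, Lemma~\ref{lem:finitesize} and the continuity of $X_L$ give $X_L(h)\le KL^{1+\sigma}$ for all $L$ and all $h\le h_c$. Put $\gamma_L(v):=G_{[-L,L]}(0,v)$ for $|v|\le L$, and $\gamma_L(v):=0$ otherwise. If $|x|\le L$ and $|v|\le L$, then $\gamma_L(v)\le G_{[-2L,2L]}(x,x+v)$. Therefore
\begin{equation}\label{eq:box}
\sum_v\gamma_L(v)\le\frac{X_{4L+1}(h)}{2L+1}\le cL^\sigma\qquad\text{for }h\le h_c .
\end{equation}

\subsection{From boxes to arbitrary volumes}

For $R\in\N$, let $G^R_\Lambda$ be the averaged two-point function for the truncated couplings $J^R(x):=J(x)\mathbf 1_{\{|x|\le R\}}$. The point $h_c$ is still that of the full model.

\begin{lemma}\label{lem:cutoff}
There is $c>0$ such that for all $h\le h_c$, $R\in\N$, finite $\Lambda$, and $x,z\in\Lambda$
\begin{gather}
\sum_{y\in\Lambda}G^R_\Lambda(x,y)\le cR^\sigma,\qquad G^R_\Lambda(x,z)\le cR^\sigma2^{-|x-z|/(cR)},\label{eq:cutoff1}\\
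G_\Lambda(x,z)\le G^R_\Lambda(x,z)+cR^{\sigma-1}.\label{eq:cutoff2}
\end{gather}
\end{lemma}

\begin{proof}
\emph{The bounds \eqref{eq:cutoff1}.} For integers $0\le l\le L$ put
\[
q_l(y):=\mathbf 1_{\{|y|>l\}}\sum_{|v|\le l}\gamma_L(v)J^R(y-v).
\]
A given pair $(v,y)$ satisfies $|v|\le l<|y|$ for at most $|y-v|$ values of $l$. So by \eqref{eq:box}
\[
\frac1{L+1}\sum_{l=0}^L\sum_yq_l(y)\le cL^{\sigma-1}\sum_y|y|J^R(y)\le c\,(R/L)^{1-\sigma}.
\]
Let $L$ be a fixed multiple of $R$, so large that the right-hand side is at most $1/2$. Then there is $l$ such that $q:=q_l$ has total mass at most $1/2$. Note that $q$ vanishes outside $[-L-R,L+R]$.

Apply Proposition~\ref{prop:ineq}(ii) to the truncated model, with $S=\Lambda\cap[x-l,x+l]$. By monotonicity and translation invariance,
\[
G^R_\Lambda(x,z)\le\gamma_L(z-x)+\sum_{y\in\Lambda}q(y-x)G^R_\Lambda(y,z).
\]
Iterating, we find
\[
G^R_\Lambda(x,z)\le\sum_{k\ge0}(q^{*k}*\gamma_L)(z-x).
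\]
The $k$-th term has total mass at most $c2^{-k}R^\sigma$, and it vanishes for $|z-x|>(k+1)(L+R)$. This proves \eqref{eq:cutoff1}.

\smallskip
\noindent\emph{The bound \eqref{eq:cutoff2}.} Interpolate linearly between $J^R$ and $J^{2R}$. By \eqref{eq:truncated} and \eqref{eq:cutoff1}, the derivative of the averaged two-point function along the interpolation is at most
\[
\sum_{v,y\in\Lambda}G^{2R}_\Lambda(x,v)\,(J^{2R}-J^R)(v-y)\,G^{2R}_\Lambda(y,z)\le cR^{-1-\sigma}R^{2\sigma}.
\]
Thus $G^{2R}_\Lambda(x,z)-G^R_\Lambda(x,z)\le cR^{\sigma-1}$. Summing this over the scales $R,2R,4R,\dots$ gives \eqref{eq:cutoff2}, because $\sigma<1$.
\end{proof}

\subsection{Beyond the critical point}

\begin{proof}[Proof of Theorem~\ref{th:twopoint}]
We may suppose that $A\neq\emptyset$. For $h\le h_c$, sum \eqref{eq:cutoff2} with $R=|A|$ over $x,z\in A$ and use \eqref{eq:cutoff1}. This gives $\E\av{M_A^2}_\Lambda\le c|A|^{1+\sigma}$.

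Now let $h=h_c+t$ with $0<t\le1$, and put $\Theta:=1+|\Lambda|t^2$. If $\Theta>|A|^{1+\sigma}$, the claim follows from \eqref{eq:apriori}. Otherwise define $b\in(0,1]$ by $b^2:=\Theta|A|^{-1-\sigma}$, and consider $\mathfrak m=\E\av{M_A}^b_\Lambda$ as a function of the parameter.

By Proposition~\ref{prop:ineq}(iii), on $[h_c,h_c+1]$ the variance over the disorder satisfies
\[
\operatorname{Var}\big[\av{M_A}^b_\Lambda\big]\le\E\av{M_A^2}^b_\Lambda-\mathfrak m^2\le\mathfrak m/b .
\]
Lemma~\ref{lem:score} then gives $|\mathfrak m'|\le c\sqrt{|\Lambda|\mathfrak m/b}$ almost everywhere. Integrating, we obtain
\[
\sqrt{\mathfrak m(h)}\le\sqrt{\mathfrak m(h_c)}+c\,t\sqrt{|\Lambda|/b}.
\]
The first bound in Proposition~\ref{prop:ineq}(iii) and the case already proved give $\mathfrak m(h_c)\le cb|A|^{1+\sigma}=c\Theta/b$. Hence $\mathfrak m(h)\le c\Theta/b$. By monotonicity in the field and Proposition~\ref{prop:ineq}(iii) once more,
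\[
\E\av{M_A^2}_\Lambda\le\E\av{M_A^2}^b_\Lambda\le\mathfrak m(h)^2+\mathfrak m(h)/b\le c\,\Theta^2/b^2=c\,\Theta|A|^{1+\sigma}.\qedhere
\]
\end{proof}

\section{Effect of disorder on the specific heat}\label{sec:main}

\subsection{Logarithmic boundary energy}

\begin{lemma}\label{lem:boundary}
There is $c>0$ with the following property. Let $h\le h_c+1$, let $\Lambda$ be finite, and let $A\subseteq\Lambda$ be an interval with $n$ sites. Then $W:=\log Z_\Lambda-\log Z_A-\log Z_{\Lambda\setminus A}$ satisfies
\[
\|W\|\le c\min\Big\{\big(1+|\Lambda|(h-h_c)_+^2\big)\log(2n),\ n^{1-\sigma}\Big\}.
\]
\end{lemma}

\begin{proof}
Switch on linearly the couplings between $A$ and $\Lambda\setminus A$. The Griffiths inequalities give
\[
0\le W\le\sum_{x\in A}\sum_{y\in\Lambda\setminus A}J(x-y)\av{\ph_x\ph_y}_\Lambda .
\]
For $k\ge0$, let $A_k$ be the set of sites of $A$ at distance less than $2^{k+1}$ from $\Z\setminus A$. Let $B_k$ be the set of sites of $\Lambda\setminus A$ at distance less than $2^{k+1}$ from $A$. Then $|A_k|\le\min\{n,2^{k+2}\}$ and $|B_k|\le2^{k+2}$. Every pair in the sum above with $2^k\le|x-y|<2^{k+1}$ lies in $A_k\times B_k$. Since correlations are non-negative,
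\[
W\le c_+\sum_{k\ge0}2^{-k(1+\sigma)}\av{M_{A_k}M_{B_k}}_\Lambda .
\]
By the Cauchy--Schwarz inequality and \eqref{eq:fourth},
\[
\big\|\av{M_{A_k}M_{B_k}}_\Lambda\big\|^2\le\E\av{M_{A_k}^2M_{B_k}^2}_\Lambda\le3\,\E\av{M_{A_k}^2}_\Lambda\,\E\av{M_{B_k}^2}_\Lambda .
\]
Put $\Theta:=1+|\Lambda|(h-h_c)_+^2$. Theorem~\ref{th:twopoint} yields
\[
\|W\|\le c\,\Theta\sum_{k\ge0}\min\{n2^{-k},1\}^{(1+\sigma)/2}\le c\,\Theta\log(2n).
\]
Using \eqref{eq:apriori} in place of Theorem~\ref{th:twopoint}, we get
\[
\|W\|\le c\sum_{k\ge0}2^{-k\sigma}\min\{n,2^k\}\le cn^{1-\sigma}.\qedhere
\]
\end{proof}

\subsection{The Harris bound}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Choose $u_0\le1/2$ so small that the $u_0$-neighborhood of $H$ lies in a compact interval of parameters. Let $h\in H$ and $u\in(0,u_0)$. We apply Theorem~\ref{th:general} with $F_n=\log Z_{[1,n]}$. Clearly $w_{-1}\le c$.

All parameters in $[h-u,h+u]$ are at most $h_c+u$. So Lemma~\ref{lem:boundary}, with $\Lambda=[1,2^{k+1}]$ and $A=[1,2^k]$, gives
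\[
w_k\le c\min\big\{(1+2^ku^2)(k+1),\ 2^{k(1-\sigma)}\big\}\qquad\text{for }k\ge0 .
\]
Let $m$ satisfy $u^{-2}\le2^m<2u^{-2}$. Then $\sum_{k<m}w_k\le cm^2$, and
\[
\sum_{k\ge m}2^{-k}w_k\le c\sum_{m\le k\le m/\sigma}(k+1)u^2+c\sum_{k>m/\sigma}2^{-k\sigma}\le c\,u^2m^2 .
\]
Hence $D_uf(h)\le cu^2m^2\le cu^2\log^2(1/u)$.
\end{proof}

\subsection{Energy correlations}

\begin{proof}[Proof of Theorem~\ref{th:energy}]
Both $\E\av{\ph_x^2\ph_y^2}_\Lambda$ and $\E[\av{\ph_x^2}_\Lambda\av{\ph_y^2}_\Lambda]$ increase with $\Lambda$. They are bounded uniformly in $h\le h_c$, by \eqref{eq:apriori} and Proposition~\ref{prop:ineq}(i). So $\E\av{\ph_x^2;\ph_y^2}_\Lambda$ converges to $\mathcal C_h(y-x)$, and $\mathcal C_h$ is even and bounded.

Let $A:=[1-n,0]$, $B:=[1,n]$, and $\Lambda\supseteq A\cup B$, and let $W$ be as in Lemma~\ref{lem:boundary}. For $x\in A$ and $y\in B$,
\[
\av{\ph_x^2;\ph_y^2}_\Lambda=\partial_{a_x}\partial_{a_y}\log Z_\Lambda=\partial_{a_x}\partial_{a_y}W .
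\]
We integrate by parts in $\omega_x$ and $\omega_y$. There are no boundary terms, because $W$ and its derivatives grow at most polynomially, while $p$ is $C^1$ on $\R$ and has Gaussian tails. Thus
\[
\sum_{x\in A}\sum_{y\in B}\E\av{\ph_x^2;\ph_y^2}_\Lambda=\frac1{\delta^2}\,\E\Big[W\sum_{x\in A}V'(\omega_x)\sum_{y\in B}V'(\omega_y)\Big]\le cn\|W\|\le cn\log(2n).
\]
We have used that the variables $V'(\omega_x)$ are independent, centered, and square integrable.

For $1\le r\le n$, exactly $r$ pairs in $A\times B$ are at distance $r$. Letting $\Lambda\uparrow\Z$, we get $\sum_{r=1}^nr\,\mathcal C_h(r)\le cn\log(2n)$. In particular $\sum_{n/2<r\le n}\mathcal C_h(r)\le c\log(2n)$. Summing over dyadic scales proves the first bound of the theorem.

For the second bound we may suppose that $\chi(h)<\infty$. Let $G(x):=\lim_{\Lambda\uparrow\Z}G_\Lambda(0,x)$. Lemma~\ref{lem:cutoff} with $R=\lceil|x|^{1/2}\rceil$ shows that $G(x)\le c|x|^{-(1-\sigma)/2}$ for $x\neq0$. By \eqref{eq:truncated}, $\mathcal C_h(x)\le2G(x)^2$. Therefore
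\[
\sum_{x\in\Z}\mathcal C_h(x)\le c\log^2(2n)+c\,\chi(h)\,n^{-(1-\sigma)/2}.
\]
The choice $n=\lceil(2+\chi(h))^{2/(1-\sigma)}\rceil$ completes the proof.
\end{proof}

\end{document}
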